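\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Alt}{\operatorname{Alt}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Chow Rings of Moduli of Stable Curves through Genus $8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational Chow ring of $\Mb_8$ is tautological, and for $g\leq 5$ we find all $n$ for which the Chow ring of $\Mb_{g,n}$ is tautological. A key step is to show that the moduli space of smooth $n$-pointed hyperelliptic curves of genus $g$ has tautological Chow ring exactly when $n\leq 4g+5$.
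\end{abstract}

\maketitle

\section{Introduction}

This article addresses a question of Canning and Larson \cite{CL}: for which $(g,n)$ is the rational Chow ring $A^*(\Mb_{g,n})$ of the moduli space of stable curves equal to its tautological subring $R^*(\Mb_{g,n})$? We prove (Theorem \ref{main}) that
\begin{equation}\label{maineq}
A^*(\Mb_{g,n})=R^*(\Mb_{g,n})\quad\text{ for } 2\leq g\leq 8 \text{ and } n\leq c(g),
\end{equation}
where $c(g)$ is given by the following table.
\begin{equation}\label{table}
\begin{tabular}{c|c|c|c|c|c|c|c}
$g$ & 2&3&4&5&6&7&8\\ \hline
$c(g)$ & 9&9&8&7&5&3&0\\ \hline
previous bound & 9&8&6&4&2&0&none
\end{tabular}
\end{equation}
Thirteen of these spaces are new, including $\Mb_8$. For $g\leq 5$ the bound $c(g)$ is sharp (Corollary \ref{classification}), so the question is now fully answered in these genera.

We recall what was known. Mumford determined $A^*(\Mb_2)$ \cite{Mum} and Faber determined $A^*(\Mb_3)$ \cite{Fab}. Keel \cite{Keel} answered the question in genus $0$, where all $n$ occur, and Belorousski \cite{Bel} in genus $1$, where the answer is $n\leq 10$. The last row of the table is the main theorem of \cite{CL}. In the other direction, there are non-tautological classes once $g\geq 2$ and $2g+n\geq 24$ \cite{GP,vZ}. More was known in cohomology: it is of Tate type when $3g+2n<25$ \cite{CLPW}, and it has been computed for $\Mb_{3,9}$ \cite{BF,CLP}. Such results do not bound the Chow groups. See \cite{Lar} for a recent survey.

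The difficulty lies in the boundary. Normalizing an irreducible curve of genus $8$ with six nodes leads to $\M_{2,12}$, whose Chow ring was unknown. With seven nodes one meets $\M_{1,14}$, whose Chow ring is infinite dimensional.

We deal with the first problem in every genus at once. Let $\Hyp_{g,n}$ be the moduli space of smooth $n$-pointed hyperelliptic curves, so that $\Hyp_{2,n}=\M_{2,n}$. We prove (Theorem \ref{hyp}) that
\begin{equation}\label{hypeq}
A^*(\Hyp_{g,n})=\Q[\psi_1,\dots,\psi_n]/(\psi_1,\dots,\psi_n)^2\quad\text{ for } n\leq 4g+5.
\end{equation}
This was known for $n\leq 2g+6$ \cite{CLhyp}. For $n\geq 4g+6$ the Chow ring over $\mathbb{C}$ is infinite dimensional (Proposition \ref{hypsharp}). The same threshold governs the Kodaira dimension of $\Hyp_{g,n}$ \cite{BM}. The proof exchanges the roles of the marked points and the branch points.

For the second problem, we show that the troublesome classes can be carried by one vertex of genus $1$ with at least eleven alternating flags, and that in our range the rest of the graph cannot absorb so much antisymmetry. Graphs with a distinguished vertex and alternating flags are used in \cite{Ward} for graph homology in genus $1$ and in \cite{PW} for weight $11$ cohomology, and symmetry arguments of this kind appear in cohomology in \cite{FP,CLPW}. The three extremal cases $(3,9)$, $(4,8)$ and $(5,7)$ are handled with a new rational equivalence on $\Mb_{2,10}$ (Proposition \ref{relation}).

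Section \ref{covers} proves a vanishing statement for a fixed set of points on the line, and Section \ref{hypsec} deduces Equation \ref{hypeq}. Alternating classes are studied in Section \ref{altsec}, and Equation \ref{maineq} is proved in Section \ref{stablesec}. The Appendix collects standard tools and the results on $\M_{g,n}$ that we quote.

\subsection*{Conventions}
We work over an arbitrary algebraically closed field $k$ of characteristic $0$, and over $\mathbb{C}$ when discussing cohomology or differential forms. Chow groups and cohomology have rational coefficients. In particular, a Deligne--Mumford stack has the Chow groups of its coarse space, and $A_*(X/G)=A_*(X)^G$ for a finite group $G$. We put $G_r=\{\pm1\}^r$. If $G_r$ acts on a vector space $V$, then $V^-$ is the subspace on which each of the $r$ standard generators acts by $-1$. Half-edges and legs of a graph are called flags.

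\section{Double Covers of the Line}\label{covers}

Fix an even number $n\geq 2$ and vectors $x_1,\dots,x_n\in k^2$ representing distinct points of $\PP^1$. Let $W_d$ be the space of binary forms of degree $d\geq 1$.

\begin{definition}
We set
$$X_d=\{(f,y)\in (W_d\setminus 0)\times k^n : y_i^2=f(x_i)\text{ for all } i\}/\mathbb{G}_m,$$
where $c\cdot(f,y)=(c^2f,cy)$. The group $G_n$ acts by changing the signs of the $y_i$. We write $X_d^\circ$ for the open subset on which $f$ has no repeated root.
\end{definition}

Let $C$ be the double cover of $\PP^1$ branched at the $x_i$, with involution $\iota$. The groups $G_d$ and $S_d$ act on $C^d$. Let $(C^d)^\circ$ consist of the $d$-tuples with distinct images in $\PP^1$. The construction in the next lemma goes back to Terasoma \cite{Ter}; see \cite{Lat} for its use on Chow groups.

\begin{lemma}\label{swap}
There are isomorphisms $A_*(X_d)^-\cong (A_*(C^d)^-)^{S_d}$ and $A_*(X_d^\circ)^-\cong (A_*((C^d)^\circ)^-)^{S_d}$.
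\end{lemma}
\begin{proof}
Let $G_r'\subset G_r$ be the subgroup of even sign changes. The quotient $D_d=X_d/G_n'$ is the double cover of $\PP W_d$ given by $w^2=\prod_i f(x_i)$, where $w=\prod_i y_i$. Thus $A_*(X_d)^-$ is the part of $A_*(D_d)$ on which $w\mapsto -w$ acts by $-1$.

Observe that $D_1=C$. Multiplication defines a map
$$C^d\to D_d,\qquad (t_j,z_j)_{j}\mapsto \Big(\prod_j t_j,\ \prod_j z_j\Big).$$
It identifies $C^d/G_d'$ with the pullback of $D_d$ along the quotient map $(\PP W_1)^d\to (\PP W_1)^d/S_d=\PP W_d$. Hence $D_d=C^d/(G_d'\rtimes S_d)$, and each standard generator of $G_d$ induces $w\mapsto -w$. This gives the first isomorphism. Restricting to forms without repeated roots gives the second.
\end{proof}

\begin{lemma}\label{independent}
If $d\geq n-1$ then $(A_*(C^d)^-)^{S_d}=0$.
\end{lemma}
\begin{proof}
The evaluation map $W_d\to k^n$ is onto, so the $y_i$ and $d+1-n$ linear functions of $f$ are free coordinates on the cone over $X_d$. Thus $X_d$ is a weighted projective space. Its Chow groups are spanned by coordinate subspaces, which $G_n$ preserves. So $A_*(X_d)^-=0$, and Lemma \ref{swap} applies.
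\end{proof}

After removing the discriminant, half as large a degree is enough.

\begin{proposition}\label{vanishing}
If $n\leq 2d$ then $A_*(X_d^\circ)^-=0$.
\end{proposition}
\begin{proof}
Let $p\in A^1(C^2)$ be half the difference of the diagonal and the graph of $\iota$. It is symmetric, it lies in $A^1(C^2)^-$, and as a correspondence it acts by $(1-\iota)/2$. Consider
$$P=\sum_{\mu}\ \prod_{\{i,j\}\in \mu}p_{ij}\ \in A^d(C^{2d}),$$
where $\mu$ runs over the perfect matchings of $\{1,\dots,2d\}$ and $p_{ij}$ is the pullback of $p$ from the factors $i,j$. This class is $S_{2d}$-invariant and lies in $A^d(C^{2d})^-$. By Lemma \ref{independent} in degree $2d$, we have $P=0$.

View $P$ as a correspondence from the first $d$ factors (the sources) to the last $d$ factors (the targets), and apply it to $z\in (A_*(C^d)^-)^{S_d}$. There are $d!$ matchings which pair each source with a target, and each of them sends $z$ to $z$. Any other matching pairs two targets $i,j$. By the projection formula it sends $z$ to a multiple of $p_{ij}$, which vanishes on $(C^d)^\circ$. Therefore $d!\,z$ restricts to $0$ on $(C^d)^\circ$. Restriction to an open set is surjective and equivariant, so $(A_*((C^d)^\circ)^-)^{S_d}=0$. We conclude by Lemma \ref{swap}.
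\end{proof}

\begin{remark}
The identity $P=0$ is a form of the finite dimensionality of the motive of a curve \cite{Kim}, and it is familiar as a tautological relation \cite{Tav,PTY}. Proposition \ref{vanishing} can also be viewed as a consequence of hard Lefschetz for the motive of the Jacobian of $C$ \cite{Kun}.
\end{remark}

\section{Pointed Hyperelliptic Curves}\label{hypsec}

In this section $g\geq 2$. We first let the points $x_i$ move to obtain Equation \ref{hypeq}, and then show that its range cannot be improved.

\subsection{The Chow ring}
Let $\CC\to\Hyp_g$ be the universal curve and $\CC^n$ its $n$-th fiber power. The group $G_n$ acts on $\CC^n$, its generator $\iota_i$ being the hyperelliptic involution in factor $i$. Let $R_n\subset A^*(\CC^n)$ be the subring generated by the relative canonical classes $K_i$ and the diagonals $\Delta_{ij}$. The space $\Hyp_{g,n}$ is the complement of the diagonals, and $K_i$ restricts to $\psi_i$.

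\begin{theorem}\label{hyp}
If $n\leq 4g+5$ then $A^*(\Hyp_{g,n})=\Q[\psi_1,\dots,\psi_n]/(\psi_1,\dots,\psi_n)^2$. In particular, $A^*(\M_{2,n})$ is tautological for $n\leq 13$.
\end{theorem}
\begin{proof}
We will use the statement for $n\leq 2$, which is contained in \cite{CLhyp}. We prove $A^*(\CC^n)=R_n$ by induction on $n\leq 4g+5$, starting from $A^*(\Hyp_g)=\Q$. The inductive hypothesis has three consequences.

(i) Classes supported on a diagonal lie in $R_n$. Indeed $\Delta_{ij}\cong\CC^{n-1}$, so such a class is $\Delta_{ij}$ times a pullback from $\CC^{n-1}$.

(ii) Classes fixed by some $\iota_i$ lie in $R_n$. Such a class is pulled back from the conic bundle $\CC^n/\iota_i\to\CC^{n-1}$. This bundle acquires a section over the finite \'etale cover given by the Weierstrass points, so the projective bundle formula holds for it with rational coefficients. Its relative canonical class pulls back to a multiple of $K_i$, because this is true on fibers and $A^1(\Hyp_g)=0$.

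(iii) Classes supported on $\iota_i\Delta_{ij}$ lie in $R_n$. This follows from (i) and (ii) on writing $\iota_ix=(x+\iota_ix)-x$.

By (ii) and the decomposition into characters of $G_n$, it remains to treat $A^*(\CC^n)^-$. The product of all the $\iota_i$ acts trivially on the coarse space, so this group vanishes for odd $n$. For $n=2$ we are done by (i) and the known case of $\Hyp_{g,2}$.

Now let $n$ be even with $4\leq n\leq 4g+4$. Let $U\subset\CC^n$ be the complement of all $\Delta_{ij}$ and $\iota_i\Delta_{ij}$. By (i) and (iii) it is enough to show $A^*(U)^-=0$. The images of the $n$ points in the quotient line define a $G_n$-invariant map $U\to\M_{0,n}$. A geometric fiber parametrizes curves $y^2=f(x)$, with $f$ of degree $d=2g+2$ and without repeated roots, together with a point above each $x_i$. Its coarse space is therefore $X_d^\circ$. Since $n\leq 2d$, Proposition \ref{vanishing} and Lemma \ref{spread}(1) give $A^*(U)^-=0$. This completes the induction.

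It follows that the $\psi_i$ generate $A^*(\Hyp_{g,n})$. The relations $\psi_i\psi_j=0$ are pulled back from $\Hyp_{g,2}$. Finally, the $\psi_i$ are linearly independent, because the $K_i$ and $\Delta_{ij}$ are independent in the cohomology of a fiber of $\CC^n\to\Hyp_g$.
\end{proof}

\subsection{Sharpness}
The next result is not needed for Equation \ref{maineq}. For $g=2$ the existence of the form used in the proof is known \cite{FP}.

\begin{proposition}\label{hypsharp}
If $n\geq 4g+6$ then $A^*(\Hyp_{g,n})$ is infinite dimensional over the ground field $\mathbb{C}$.
\end{proposition}
\begin{proof}
First let $n=4g+6$ and $d=2g+2$. We construct a nonzero square-integrable rational form of top degree on $\Hyp_{g,n}$. Split variables $x_1,\dots,x_n$ into four groups of size $g$ and three pairs. Let $Q(x)$ be the product of the Vandermonde determinants of the four groups and the $(g-1)$-st powers of the differences of the three pairs. With $w^2=\prod_{i,j}(x_i-t_j)$, put
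$$\Omega=\frac{Q(x)\prod_{j<l}(t_j-t_l)}{w}\cdot\frac{dx_1\cdots dx_n\,dt_1\cdots dt_d}{\operatorname{vol}\mathrm{PGL}_2}.$$
The coefficient is a product of powers of differences and has degree $-2$ in each variable. So $\Omega$ is a regular form of top degree on the double cover $Z$ of $\M_{0,n+d}$ defined by $w$. It is invariant under permutations of the $t_j$. Sending a curve $y^2=\prod_j(x-t_j)$ with points $(x_i,y_i)$ to $(x,t,\prod_i y_i)$ gives a dominant, generically finite rational map $\Hyp_{g,n}\dashrightarrow Z/S_d$. It is thus enough to check that $\Omega$ is square-integrable on $Z$.

Consider a boundary divisor of $\Mb_{0,n+d}$ along which $a$ of the $x_i$ and $b$ of the $t_j$ collide. Passing to the complementary set if necessary, we may assume $a\leq 2g+3$. In a transverse coordinate $\epsilon$, the form is $\epsilon^{F}d\epsilon/\epsilon$ times a regular factor, where
$$F=\nu+(a+b-1)+\binom{b}{2}-\frac{ab}{2}=\nu+2+\frac{(b-2)(b+3-a)}{2}$$
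and $\nu\geq 0$ is the order of vanishing of $Q$. As the boundary has normal crossings, we need only show $F>0$. For $a\leq 2$ this is immediate from $a+b\geq 2$.

Suppose $a\geq 3$. Say the colliding $x_i$ include $u_r$ from the $r$-th group and $e$ from the three pairs. Then $\nu\geq\sum_r\binom{u_r}{2}+(g-1)\max(0,e-3)$. If $e>3$, there is room to move $e-3$ points into the four groups, and each move raises $\sum_r\binom{u_r}{2}$ by at most $g-1$. So in all cases $\nu$ is at least the minimum of $\sum_r\binom{u_r}{2}$ subject to $\sum_r u_r=a-3$. By convexity,
$$F\geq \frac{(a-3)(a-7)}{8}+2-\frac{(a-5)^2}{8}=\frac32 .$$

Hence a smooth projective model of $\Hyp_{g,n}$ has a nonzero holomorphic form of top degree. By the Mumford--Roitman theorem \cite[Theorem 10.17]{Voi}, its zero-cycles are not all equivalent to cycles on one proper closed subset. So $A_0(\Hyp_{g,n})$ is infinite dimensional.

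To pass from $n$ to $n+1$, view $\Hyp_{g,n+1}$ as the universal curve $\pi$ over $\Hyp_{g,n}$ minus its sections $\sigma_i$. If $\pi^*x=\sum_i\sigma_{i*}y_i$, then multiplying by the relative canonical class and pushing forward gives $(2g-2)x=\sum_i\psi_iy_i$. So the kernel of $A^*(\Hyp_{g,n})\to A^*(\Hyp_{g,n+1})$ lies in the ideal $I=(\psi_1,\dots,\psi_n)$. If the target were finite dimensional, so would be $A^*(\Hyp_{g,n})/I$. Since $I$ is finitely generated and $I^2=0$, so would be $A^*(\Hyp_{g,n})$.
\end{proof}

\section{Alternating Classes}\label{altsec}

Call a class \emph{alternating} in a set of markings if the symmetric group of that set acts on it by the sign character. If no set is named, we mean all the markings, and $\Alt$ denotes the projector onto such classes. For a subset $B$ of the markings, $\pi_B$ is the map which forgets the markings outside $B$.

\subsection{Genus zero and one}
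We begin with a variant of the bounds in \cite{FP} on the symmetric group representations spanned by boundary strata.

\begin{lemma}\label{zero}
If $b\geq 2$ and $e\leq 2$, then no nonzero class on $\Mb_{0,b+e}$ is alternating in the first $b$ markings.
\end{lemma}
\begin{proof}
The Chow ring is spanned by strata \cite{Keel}, so it suffices to show that each stratum class is fixed by a transposition in $S_b$. This is clear if some vertex carries two of the first $b$ legs. Otherwise the tree has at least two vertices, and each end vertex carries one of the last $e$ legs. Then $e=2$ and the tree is a path with trivalent vertices. The stratum is a point, and all points of $\Mb_{0,b+e}$ have the same class.
\end{proof}

\begin{lemma}\label{boundary}
Let $b\geq 2$, and let $\xi$ be the gluing map to $\Mb_{1,b}$ of a graph with at least one edge. Then $\Alt\circ\,\xi_*=0$ and $\xi^*\circ\Alt=0$. Moreover, $\Alt$ kills all tautological classes and all multiples of $\psi_i$, and $\psi_i\alpha=0$ for alternating $\alpha$. The same holds in cohomology.
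\end{lemma}
\begin{proof}
We may assume that the graph has one edge. It then has a vertex of genus $0$ with $s\geq 2$ legs and at most two other flags. By Lemma \ref{zero} and the K\"unneth property (Lemma \ref{spread}), no nonzero class on the source of $\xi$ is alternating in these $s$ legs. This gives the first two assertions. The rest follows because, in genus $1$, each $\psi_i$ is a combination of boundary divisors and every tautological class of positive degree is supported on the boundary.
\end{proof}

The next lemma is an analogue for Chow groups of the description of the pure cohomology of $\M_{1,m}$ in \cite[Section 2.2]{CLP}.

\begin{lemma}\label{one}
The group $A^*(\M_{1,m})$ is spanned by $1$ and the restrictions of the classes $\pi_B^*\alpha$, where $|B|\geq 11$ and $\alpha\in A^*(\Mb_{1,B})$ is alternating.
\end{lemma}
\begin{proof}
For $m\leq 10$ this is Theorem \ref{known}. Let $m\geq 11$, and let $V\subset A^*(\M_{1,m})$ be the span of the pullbacks along the $m$ maps forgetting one marking. We claim that a class $x$ fixed by a transposition lies in $V$. Granting this, every transposition acts by $-1$ on the quotient by $V$. So any class is congruent modulo $V$ to its alternation, which lifts to an alternating class on $\Mb_{1,m}$. The lemma then follows by induction on $m$.

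To prove the claim, take the transposition to be $(1\,2)$. Let $E\to S=\M_{1,\{3,\dots,m\}}$ be the universal curve, with origin $p_m$. Then $\M_{1,m}$ is open in $E\times_SE$, and $x$ is pulled back from the relative symmetric square of $E$. The sum map makes this symmetric square a $\PP^1$-bundle over $E$. The pairs containing $p_m$ form a section whose preimage misses $\M_{1,m}$. Hence $x=s^*\beta$ for some $\beta\in A^*(E)$, where $s\colon\M_{1,m}\to E$ is the sum of $p_1$ and $p_2$ in the group law.

On the universal curve over $\M_{1,m}$, the divisor class $[s]+[p_m]-[p_1]-[p_2]$ is trivial on fibers. It is already defined over $\M_{1,\{1,2,m\}}$, which has $A^1=0$, so it vanishes. Multiplying it by the pullback of $\beta$ and pushing forward gives
$$s^*\beta=p_1^*\beta+p_2^*\beta-p_m^*\beta .$$
The first term is pulled back by forgetting $p_2$, and the other two by forgetting $p_1$. So $x\in V$.
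\end{proof}

\subsection{Stars}

\begin{definition}
A \emph{star} is a stable graph $\Gamma$ together with
\begin{enumerate}
\item a distinguished vertex $v$ of genus $1$ which meets every edge, and
\item a set $B$ of at least $11$ flags at $v$.
\end{enumerate}
A \emph{star class} on $\Mb_{g,n}$ is a class of the form
\begin{equation}\label{starclass}
\xi_{\Gamma*}\Big(\pi_B^*\alpha\times\prod_{w\neq v}\gamma_w\Big),
\end{equation}
where $\Gamma$ is a star of genus $g$ with $n$ legs, $\alpha\in A^*(\Mb_{1,B})$ is alternating, and each $\gamma_w$ is a tautological class on the moduli space of the vertex $w$.
\end{definition}

\begin{proposition}\label{span}
If $2g+n\leq 17$ and $(g,n)\neq(8,1)$, then $A^*(\Mb_{g,n})$ is spanned by tautological classes and star classes.
\end{proposition}
\begin{proof}
Let $\Gamma$ be a stable graph of genus $g$ with $n$ legs. The positive integers $2g_w-2+n_w$ attached to its vertices add up to $2g-2+n\leq 15$. So at most one vertex has genus $1$ and valence at least $11$. Every other vertex has $A^*(\M_{g_w,n_w})=R^*(\M_{g_w,n_w})$, by Theorem \ref{hyp} in genus $2$ and by Theorem \ref{known} otherwise. By Lemma \ref{spread}, the Chow group of $\prod_w\M_{g_w,n_w}$ is spanned by exterior products. By Lemma \ref{one}, we may take these to be products of tautological classes, with possibly one factor $\pi_B^*\alpha$ at a vertex $v$ of genus $1$.

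Apply excision to the stratification by dual graphs. We find that $A^*(\Mb_{g,n})$ is spanned by tautological classes and by classes as in Equation \ref{starclass}, except that some edges may miss $v$. Contract those edges. Gluing maps preserve tautological classes, so the result is a star class.
\end{proof}

By an \emph{elliptic tail} we mean a vertex of genus $1$ and valence $1$.

\begin{lemma}\label{count}
If $g+n\leq 11$, every star class on $\Mb_{g,n}$ vanishes. If $g+n=12$, the star of a nonzero star class has the following form:
\begin{enumerate}
\item $|B|=11$, and every vertex other than $v$ is an elliptic tail;
\item there is at most one loop, and exactly one of its two flags lies in $B$;
\item every other flag at $v$ lies in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the class in Equation \ref{starclass} is nonzero. We use repeatedly that $\xi_{\Gamma*}$ is invariant under automorphisms of $\Gamma$. Let $e_0$ be the number of legs at $v$ which are not in $B$. For a loop $\ell$, let $b_\ell$ be the number of its flags in $B$. For a vertex $w\neq v$, let $b_w$ be the number of its flags which are joined to $B$, and let $e_w$ be the number of its other flags. A loop contributes $1$ to $g+n$, and the vertex $w$ with its edges and legs contributes $g_w+b_w+e_w-1$. Therefore
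\begin{equation}\label{excess}
g+n-1-|B|=e_0+\sum_\ell(1-b_\ell)+\sum_{w\neq v}(g_w+e_w-1).
\end{equation}

If $b_\ell=2$, flipping $\ell$ changes the sign of the class. So $b_\ell\leq 1$. Next, permuting the $b_w$ edges from $w$ to $B$ shows that $\gamma_w$ may be replaced by its alternation in these flags. If $g_w=0$ and $e_w\leq 1$, then $b_w\geq 2$ by stability, and this alternation vanishes by Lemma \ref{zero}. So this case does not occur. It follows that all terms on the right of Equation \ref{excess} are non-negative, and $g+n\geq |B|+1\geq 12$.

If $g+n=12$, then $|B|=11$ and all these terms vanish. Thus $e_0=0$, every $b_\ell=1$, and every $(g_w,e_w)=(1,0)$. Lemma \ref{boundary} then forces $b_w=1$. Finally, exchanging two loops would act on $B$ by a transposition, so there is at most one loop.
\end{proof}

\subsection{A relation in genus two}
The first case with $g+n=12$ beyond genus $1$ is $\Mb_{2,10}$. Label the markings of $\Mb_{1,11}$ by $1,\dots,10,a$, and let $\pi\colon\Mb_{1,12}\to\Mb_{1,11}$ forget a further marking $b$. Let
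$$\xi\colon\Mb_{1,12}\to\Mb_{2,10},\qquad \eta\colon\Mb_{1,11}\times\Mb_{1,1}\to\Mb_{2,10}$$
be the maps which glue $a$ to $b$, and $a$ to an elliptic tail, respectively. The group $A^*(\Mb_{1,1})$ has basis $1,\psi$, and $\psi$ has degree $1/24$. For alternating $\alpha\in A^*(\Mb_{1,11})$, put
$$N(\alpha)=\xi_*\pi^*\alpha,\qquad T(\alpha)=\eta_*(\alpha\times 1),\qquad T'(\alpha)=\eta_*(\alpha\times\psi).$$
We extend these operators to all of $A^*(\Mb_{1,11})$ by precomposing with $\Alt$. The relations below are suggested by the descriptions of $H^{11}$ and $H^{13}$ in \cite{CLP11,CLPW}, but we need them in the Chow ring.

\begin{proposition}\label{relation}
For alternating $\alpha\in A^*(\Mb_{1,11})$ we have $N(\alpha)=-24\,T(\alpha)$ and $T'(\alpha)=0$.
\end{proposition}
\begin{proof}
Let $z$ be either $N(\alpha)+24\,T(\alpha)$ or $T'(\alpha)$. The transposes of our three operators are
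$$N^t=\Alt\circ\,\pi_*\xi^*,\qquad T^t=\Alt\circ\,\mathrm{pr}_{1*}\eta^*,\qquad T'^t=\Alt\circ\,\mathrm{pr}_{1*}(\psi\cdot\eta^*).$$

\textbf{Claim:} If $\eta^*z=0$ and $N^tz=0$, then $z=0$.

By Proposition \ref{span} and Lemma \ref{count}, the Chow group of $\Mb_{2,10}$ is spanned by tautological classes and the images of $N$, $T$ and $T'$, over every algebraically closed extension of $k$. Apply Lemma \ref{spread}(2) with $Y=\Mb_{2,10}$. We can then write the diagonal as
$$\Delta=\sum_i\tau_i\times y_i+\sum_{F\in\{N,T,T'\}}(F\times\mathrm{id})\beta_F,$$
with $\tau_i$ tautological and $\beta_F\in A^*(\Mb_{1,11}\times\Mb_{2,10})$. Letting both sides act on $z$ gives
$$z=\sum_i\deg(z\tau_i)\,y_i+\sum_F\beta_{F*}(F^tz).$$
The second sum vanishes by hypothesis. For the first, note that $\deg(F(\alpha)\tau_i)=\deg(\alpha\cdot F^t\tau_i)$. Here $F^t\tau_i$ is the alternation of a tautological class, so it is zero by Lemma \ref{boundary}. This proves the claim.

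It remains to compute the pullbacks, which we do with Equation \ref{gluing}. By Lemma \ref{boundary}, we may discard every term in which $\alpha$ is restricted to the boundary or multiplied by a $\psi$ class. Let $\gamma\in A^*(\Mb_{1,1})$, let $x=\pi^*\alpha$, and let $D\subset\Mb_{1,12}$ be the section of $\pi$ along which $b$ meets $a$.

\textbf{Case I: $\eta$ with itself.} The only graph with two edges has two elliptic tails and a vertex of genus $0$, and it restricts $\alpha$ to the boundary. The excess term gives
\begin{equation}\label{I}
\eta^*\eta_*(\alpha\times\gamma)=-\alpha\times\psi\gamma .
\end{equation}

\textbf{Case II: $\xi$ with $\eta$.} The fiber product has two components, according to whether the loop lies on the marked component or on the tail. The first restricts $\alpha$ to the boundary. The second is $\Mb_{1,11}\times\Mb_{0,3}\cong D$. The pushforward of $1$ along $\Mb_{0,3}\to\Mb_{1,1}$ has degree $1$, so it equals $24\psi$. Thus
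\begin{equation}\label{II}
\eta^*N(\alpha)=24\,\alpha\times\psi,\qquad N^tT(\alpha)=\pi_*(Dx)=\alpha,\qquad N^tT'(\alpha)=0 .
\end{equation}

\textbf{Case III: $\xi$ with itself.} Let $\sigma$ exchange $a$ and $b$. The excess terms of $\xi^*\xi_*x$ are $-(\psi_a+\psi_b)(x+\sigma x)$. Recall that $\psi_a=\pi^*\psi_a+D$ and $\pi_*\psi_b=11$, and note that $\sigma$ is the identity on $D$. Hence $\psi_ax=Dx$ and $\psi_b\,\sigma x=\sigma(Dx)=Dx$, and each of these pushes forward to $\alpha$. Also $\pi_*(\psi_bx)=11\alpha$. Lastly $\pi_*(\psi_a\,\sigma x)=\psi_a\,\pi_*\sigma x+\alpha$, whose alternation is $\alpha$. So the excess terms contribute $-14\alpha$ to $N^tN(\alpha)$.

The other terms are indexed by graphs $\Lambda$ with two non-separating edges, whose flags are labeled $a,b$ and $a',b'$. Such a graph contributes $\Alt q_*q'^*\alpha$. Here $q\colon\Mb_\Lambda\to\Mb_{1,11}$ cuts the first edge and forgets $b$, and $q'$ cuts the second edge and forgets $b'$. The contribution vanishes if $q$ or $q'$ factors through the boundary. Now $\Lambda$ is either a vertex of genus $0$ with two loops, or a vertex of genus $0$ joined twice to a vertex of genus $1$. For both maps to avoid the boundary, we must be in the second case, and the vertex of genus $0$ must become unstable when either $b$ or $b'$ is forgotten. Its flags are therefore $b$, $b'$ and one leg $i$. Then $q$ and $q'$ are isomorphisms which differ by the transposition $(i\ a)$, so the contribution is $-\alpha$. There are ten choices of $i$, and we obtain
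\begin{equation}\label{III}
N^tN(\alpha)=-14\alpha-10\alpha=-24\alpha .
\end{equation}

Equations \ref{I}, \ref{II} and \ref{III}, together with $\psi^2=0$, show that both choices of $z$ satisfy the hypotheses of the claim.
\end{proof}

\section{Application to Stable Curves}\label{stablesec}

\subsection{Tautological Chow rings}

\begin{theorem}\label{main}
Let $2\leq g\leq 8$ and $n\leq c(g)$, with $c(g)$ as in Equation \ref{table}. Then $A^*(\Mb_{g,n})=R^*(\Mb_{g,n})$. In particular, the Chow ring of $\Mb_8$ is tautological.
\end{theorem}
\begin{proof}
All these pairs satisfy the hypotheses of Proposition \ref{span}, so it suffices to show that every star class vanishes. If $g+n\leq 11$ this is Lemma \ref{count}. The remaining pairs are $(3,9)$, $(4,8)$ and $(5,7)$, for which $g+n=12$.

For these, consider a star class of the shape described in Lemma \ref{count}. If the star has a loop, the class is obtained from $N(\alpha)\in A^*(\Mb_{2,10})$ by attaching decorated elliptic tails to some of the markings. By Proposition \ref{relation} we may replace $N(\alpha)$ with $-24\,T(\alpha)$. So we may assume that there is no loop. The star then has $g-1\geq 2$ elliptic tails, and we may assume that each is decorated by $1$ or $\psi$.

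If some tail carries $\psi$, the class is obtained from $T'(\alpha)=0$ by attaching the other tails, so it vanishes. Otherwise two tails carry $1$. Exchanging them is an automorphism of the star which changes the sign of $\alpha$, so the class again vanishes.
\end{proof}

When $A^*(\Mb_{g,n})=R^*(\Mb_{g,n})$, the cycle class map is an isomorphism \cite[Section 2.2]{Lar}. So for the pairs in Theorem \ref{main} the Chow ring satisfies Poincar\'e duality, and it is determined by the intersection numbers of tautological classes.

\subsection{Odd cohomology}
To see that the bounds are sharp for $g\leq 5$, we exhibit star classes in cohomology. The first three cases below are known \cite{BF,CLP11}, and the fourth is proved by the method of \cite{CLP11}.

\begin{proposition}\label{odd}
If $2\leq g\leq 5$ and $n>c(g)$, then $\Mb_{g,n}$ has nonzero cohomology in some odd degree.
\end{proposition}
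\begin{proof}
Pullback along forgetful maps is injective, so we may take $n=c(g)+1$. The group $H^{11}(\Mb_{1,11})$ is nonzero and consists of alternating classes \cite[Section 2.2]{CLP}. Fix a nonzero element $\omega$ of it. Let $\Gamma$ be the star without loops in which $v$ has valence $11$ and carries all the legs, and whose other vertices and their decorations $\gamma$ are as follows.
$$
\begin{array}{c|c|c}
(g,n)&\text{other vertices}&\gamma\\ \hline
(2,10)&\Mb_{1,1}&1\\
(3,10)&\Mb_{2,1}&1\\
(4,9)&\Mb_{2,2}&\psi_1-\psi_2\\
(5,8)&\Mb_{2,2}\times\Mb_{1,1}&(\psi_1-\psi_2)\times 1
\end{array}
$$
We compute $\xi_\Gamma^*\xi_{\Gamma*}(\omega\times\gamma)$ by Equation \ref{gluing}. A term is indexed by a graph $\Lambda$ with two contractions to $\Gamma$, and $\omega\times\gamma$ is pulled back along the first. By Lemma \ref{boundary}, the term vanishes unless the preimage of $v$ under the first contraction is a single vertex $u$ of genus $1$ and valence $11$.

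The quantity $2g_w-2+n_w$ is positive and additive under contraction. It equals $11$ at $u$ and at $v$, and it is at most $4$ at the other vertices of $\Gamma$. So $u$ is also the whole preimage of $v$ under the second contraction. Both contractions therefore retain exactly the edges at $u$. Hence $\Lambda=\Gamma$, and they differ by an automorphism. The class $\omega\times\gamma$ is invariant under automorphisms and $\psi_i\omega=0$, so
$$\xi_\Gamma^*\xi_{\Gamma*}(\omega\times\gamma)=\pm|\operatorname{Aut}\Gamma|\ \omega\times\Big(\gamma\prod_h\psi_h\Big),$$
where $h$ runs over the flags at the vertices other than $v$. This is nonzero, because $\psi_1\neq 0$ on $\Mb_{1,1}$ and on $\Mb_{2,1}$, and
$$\int_{\Mb_{2,2}}\psi_1^2\cdot\psi_1\psi_2(\psi_1-\psi_2)=\frac1{384}-\frac{29}{5760}\neq 0 .$$
Thus $\xi_{\Gamma*}(\omega\times\gamma)$ is a nonzero class of odd degree.
\end{proof}

\begin{corollary}\label{classification}
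For $2\leq g\leq 5$ the following are equivalent:
\begin{enumerate}
\item $n\leq c(g)$;
\item the Chow ring of $\Mb_{g,n}$ is tautological;
\item the cohomology ring of $\Mb_{g,n}$ is tautological;
\item $\#\Mb_{g,n}(\mathbb{F}_q)$ is a polynomial in $q$;
\item the odd cohomology of $\Mb_{g,n}$ vanishes.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{main} gives $(1)\Rightarrow(2)$ and Proposition \ref{odd} gives $(5)\Rightarrow(1)$. The implications $(2)\Rightarrow(3)\Rightarrow(4)$ hold for all $(g,n)$ \cite[Sections 2.2 and 2.4]{Lar}, and $(4)\Rightarrow(5)$ is the theorem of van den Bogaart and Edixhoven \cite{BE}.
\end{proof}

\begin{remark}
We do not claim that $c(g)$ is sharp for $g\geq 6$. Our proof would cover $\Mb_{8,1}$ if $A^*(\M_{8,1})$ were known to be tautological. On the other hand, $\Mb_9$ has a stratum which is a quotient of $\M_{2,14}$, and Proposition \ref{hypsharp} shows that a further idea is needed there.
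\end{remark}

\appendix
\section{Chow Groups and Gluing Maps}

\subsection{Spreading out}
The following is a standard argument; compare \cite{Tot}. By an \emph{operator} we mean a linear combination of composites of flat pullbacks, proper pushforwards and exterior products with fixed classes. An operator $F\colon A_*(Z)\to A_*(X)$ induces $F\times\mathrm{id}\colon A_*(Z\times Y)\to A_*(X\times Y)$ for any $Y$. All spaces are separated Deligne--Mumford stacks of finite type over $k$.

\begin{lemma}\label{spread}\leavevmode
\begin{enumerate}
\item Let $G_r$ act on $X$, and let $X\to Y$ be an invariant map to a variety. If $A_*(X_y)^-=0$ for every geometric point $y$ of $Y$, then $A_*(X)^-=0$.
\item Let $F_j\colon A_*(Z_j)\to A_*(X)$ be operators whose images span after base change to every algebraically closed extension of $k$. Then for every $Y$ the images of the $F_j\times\mathrm{id}$ span $A_*(X\times Y)$.
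\end{enumerate}
\end{lemma}
\begin{proof}
We may replace $Y$ by its coarse space and argue by Noetherian induction on $Y$, which we may take to be integral. Let $L$ be its function field. By hypothesis, a given class vanishes, respectively has the required expression, over $\overline{L}$. This then holds over a finite extension of $L$. Pushing forward and dividing by the degree shows that it holds over $L$, and so over a dense open subset of $Y$. The error term is supported over a proper closed subset. In (1) we project it to the anti-invariant part, and in both cases the inductive hypothesis applies.
\end{proof}

Taking the $Z_j$ to be points gives the \emph{K\"unneth property}. If the tautological classes span the Chow groups of $X$ over all algebraically closed extensions of $k$, then $A_*(X)\otimes A_*(Y)\to A_*(X\times Y)$ is onto for every $Y$.

\subsection{Gluing maps}
For a stable graph $\Gamma$, let $\Mb_\Gamma=\prod_w\Mb_{g_w,n_w}$, and let $\xi_\Gamma\colon\Mb_\Gamma\to\Mb_{g,n}$ be the gluing map. By \cite[Appendix A]{GP}, the fiber product of $\xi_\Gamma$ and $\xi_{\Gamma'}$ is a disjoint union of spaces $\Mb_\Lambda$. The union is over isomorphism classes of stable graphs $\Lambda$ equipped with contractions to $\Gamma$ and to $\Gamma'$ such that each edge is retained by at least one of them. Writing $\rho$ and $\rho'$ for the maps from $\Mb_\Lambda$ to $\Mb_\Gamma$ and $\Mb_{\Gamma'}$, we have
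\begin{equation}\label{gluing}
\xi_\Gamma^*\,\xi_{\Gamma'*}\,x=\sum_\Lambda\rho_*\Big(\rho'^*x\cdot\prod_{\{h,h'\}}(-\psi_h-\psi_{h'})\Big),
\end{equation}
where the product is over the edges retained by both contractions. The formula holds in Chow groups and in cohomology.

\subsection{Smooth curves of low genus}

\begin{theorem}\label{known}
We have $A^*(\M_{g,n})=\Q$ for $g=0$, and for $g=1$ and $n\leq 10$ \cite{Bel}. We have $A^*(\M_{g,n})=R^*(\M_{g,n})$ in the following cases:
\begin{itemize}
\item $g=3,4$ and $n\leq 11$; $g=5$ and $n\leq 7$; $g=6$ and $n\leq 5$ \cite{CL};
\item $g=7$ and $n\leq 3$ \cite{CLP};
\item $g=8$ and $n=0$ \cite{CL789}.
\end{itemize}
\end{theorem}

Statements of this kind hold over every algebraically closed field of characteristic $0$ once they hold over $\mathbb{C}$. Indeed, any cycle is defined over a countable algebraically closed field, which embeds in $\mathbb{C}$. Extension of scalars is injective on rational Chow groups, and the tautological classes are defined over $\Q$.

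\end{document}
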